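\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\dc}{\mathrm d^c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\I}{\mathcal I}

\title{Recovering a hypersurface from its complement}
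\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Let $H\subset\PP^n$ be a smooth connected hypersurface of degree $d$, with $(n,d)\ne(2,3)$. Wang proved that a smooth projective variety $X$ which compactifies the complex manifold $\PP^n\setminus H$ by a smooth connected divisor $Y$ is isomorphic to $\PP^n$, and left open whether $(X,Y)\cong(\PP^n,H)$. We prove this isomorphism of pairs for a general $H$ in every such dimension and degree, for every surface in $\PP^3$, and for every cubic threefold. For arbitrary $H$ we show that only finitely many pairs occur. The main ingredient is that the pure part of the middle cohomology of any smooth affine variety, as a polarized Hodge structure, is invariant under biholomorphisms.
\end{abstract}

\section{Introduction}\label{sec:intro}

A biholomorphism between affine varieties need not be meromorphic at infinity, so it gives no direct comparison of their boundary divisors. Wang~\cite{Wang} showed that the complement of a smooth hypersurface $H\subset\PP^n$ nevertheless determines the ambient variety: any smooth projective compactification with smooth connected boundary is $\PP^n$. Whether it determines the pair $(\PP^n,H)$ is left open there. We prove the following theorem.

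\begin{theorem}\label{thm:main}
Let $H\subset\PP^n$ be a smooth connected hypersurface of degree $d$, with $(n,d)\neq(2,3)$. Consider the pairs $(X,Y)$, where $X$ is a smooth projective variety and $Y\subset X$ is a smooth connected divisor, such that
\[
X\setminus Y\ \cong\ \PP^n\setminus H
\]
biholomorphically.
\begin{enumerate}
\item If $H$ lies in a certain nonempty Zariski open subset of the space of hypersurfaces of degree $d$, then every such pair is isomorphic to $(\PP^n,H)$.
\item The same conclusion holds for every $H$ if $n=3$, if $(n,d)=(4,3)$, if $d\leq2$, or if $d\geq n+2$.
\item For every $H$, these pairs form finitely many isomorphism classes, whose number is bounded in terms of $n$ and $d$.
\end{enumerate}
\end{theorem}

No generality is required of $(X,Y)$ in (1). The case $d=1$ is due to Li--Zhou~\cite{LZ}; see also Li--Peternell~\cite{LP}. Once $X\cong\PP^n$ is known, the case $d=2$ is immediate, and the case $d\geq n+2$ follows from Sakai's integrable pluricanonical forms~\cite{Sakai}. The new range is $3\leq d\leq n+1$. There the complement has no nonzero integrable pluricanonical forms, and for $d\leq n$ it is an Oka manifold~\cite[Corollary~5.11]{ADGWX}. Symplectic homology, the tool of \cite{LZ} and \cite{Wang}, does not change when $H$ is deformed. A different invariant is therefore needed.

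For a smooth affine variety $V$ of dimension $n$, let $\Lambda(V)$ be the quotient of $H^n_c(V;\Z)$ by the radical of the cup product pairing. As a lattice with a bilinear form it depends only on the oriented manifold $V$. The algebraic structure gives it a polarized Hodge structure of weight $n$, with $\Lambda(V)\otimes\Q=\Gr^W_nH^n_c(V;\Q)$.

\begin{theorem}\label{thm:hodge}
Every biholomorphism $V\to V'$ between smooth affine varieties induces an isomorphism of polarized Hodge structures $\Lambda(V)\cong\Lambda(V')$.
\end{theorem}

For an algebraic isomorphism this is part of Deligne's theory~\cite{Deligne}. The point is that nothing is assumed about growth at infinity. Mixed Hodge structures in general are not biholomorphic invariants of affine varieties. For example, let $L$ be a nontorsion line bundle on a once-punctured elliptic curve $C$. The complement of its zero section is biholomorphic to $C\times\C^*$, but the mixed Hodge structure on its first cohomology is not split.

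Earlier work on recovering $H$ concerns algebraic isomorphisms. Blanc--Poloni--van Santen~\cite{BPS} construct nonisomorphic singular hypersurfaces with isomorphic complements for all $n,d\geq3$ with $(n,d)\neq(3,3)$, and show that cubic surfaces with isomorphic complements are piecewise isomorphic. Like them and Dubouloz--Kishimoto~\cite{DK}, we pass to the cyclic cover of the complement. The use of the periods of this cover to record the moduli of $H$ is familiar from Allcock--Carlson--Toledo~\cite{ACT}.

Theorem~\ref{thm:main} does not settle the question in every case. If $n\geq4$, $3\leq d\leq n+1$ and $(n,d)\neq(4,3)$, there may be a proper closed set of hypersurfaces for which we obtain only finiteness. A global Torelli theorem for cyclic covers of $\PP^n$ would remove it. For plane cubics the method gives nothing, since the relevant Hodge structure is that of a cubic surface and has no moduli.

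\subsection{Outline of the argument}

By Wang's theorem it suffices to compare two hypersurfaces $\{f=0\}$ and $\{g=0\}$ in $\PP^n$. A biholomorphism of their complements lifts to the universal covers $\{f=1\}$ and $\{g=1\}$, which are affine. Theorem~\ref{thm:hodge} then identifies the primitive Hodge structures of the projective hypersurfaces $\{w^d=f\}$ and $\{w^d=g\}$.

Theorem~\ref{thm:hodge} rests on three observations. A class of type $(p,q)$ in $\Lambda(V)$ has compactly supported representatives which are as close as we like, in $L^2$, to being of type $(p,q)$. A small multiple of the K\"ahler metric of $V$, restricted to any compact set, extends to a K\"ahler metric on a compactification of $V'$. Finally, the $L^2$ norm of a form of middle degree does not see this small multiple.

Section~\ref{sec:covers} carries out the reduction to cyclic covers. Section~\ref{sec:metrics} constructs the forms and the metrics, and Section~\ref{sec:hodge} proves Theorem~\ref{thm:hodge}. Section~\ref{sec:torelli} recovers a general $f$ from the Hodge structure of its cover. Section~\ref{sec:finish} assembles the cases of Theorem~\ref{thm:main}.

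\subsection{Conventions}

Varieties are complex and irreducible, except that the parameter space $\I$ of Section~\ref{sec:torelli} may be reducible. We put $\dc=i(\bar\partial-\partial)$, and write $\|\cdot\|_\omega$ for the $L^2$ norm defined by a K\"ahler form $\omega$. A \emph{Hodge isometry} is an isomorphism of integral Hodge structures preserving the cup product pairing. For the standard facts of K\"ahler Hodge theory we refer to \cite{VoisinBook}.

Let $S=\C[x_0,\dots,x_n]$, and let $B\subset S_d$ be the set of forms of degree $d$ defining smooth hypersurfaces. For $f\in B$ put $H_f=\{f=0\}$ and $U_f=\PP^n\setminus H_f$. We write $f\sim g$ when $f$ and $g$ lie in one orbit of $G=\GL_{n+1}(\C)$, or equivalently when $(\PP^n,H_f)\cong(\PP^n,H_g)$.

\section{Cyclic covers and the reduction to two hypersurfaces}\label{sec:covers}

We begin by replacing the unknown pair with a second hypersurface. Assume $n\geq2$, and for $f\in B$ set
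\[
V_f=\{f=1\}\subset\C^{n+1},\qquad Z_f=\{w^d=f(x)\}\subset\PP^{n+1}.
\]
Both are smooth of dimension $n$, and $V_f$ is the complement in $Z_f$ of the hyperplane section $\{w=0\}\cong H_f$. The group $\mu_d$ acts on $Z_f$ by $w\mapsto\zeta w$. It acts freely on $V_f$, with quotient $U_f$.

\begin{lemma}\label{lem:lift}
If $U_f$ and $U_g$ are biholomorphic, then $\deg f=\deg g$, and there is a biholomorphism $V_f\to V_g$ which conjugates the group $\mu_d$ onto the group $\mu_d$.
\end{lemma}

\begin{proof}
The variety $V_f$ is the Milnor fiber of an isolated singularity, so it is $(n-1)$-connected~\cite{Milnor}. Hence $V_f\to U_f$ is the universal cover and $\pi_1(U_f)\cong\mu_d$. Any lift of the given biholomorphism has the stated property.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $(X,Y)$ be as in Theorem~\ref{thm:main}, with $H=H_f$ and $n\geq2$. Then $(X,Y)\cong(\PP^n,H_g)$ for some $g\in B$ such that $U_g$ is biholomorphic to $U_f$.
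\end{proposition}

\begin{proof}
Theorem~1.1 of \cite{Wang} states that a smooth projective variety $X$, containing a smooth connected divisor $Y$ with $X\setminus Y$ biholomorphic to the complement of a smooth connected hypersurface of $\PP^n$, is isomorphic to $\PP^n$. Thus $Y$ is a smooth hypersurface of $\PP^n$, and its degree is $d$ by Lemma~\ref{lem:lift}.
\end{proof}

This is our only use of \cite{Wang}. Everything proved below about two hypersurfaces in $\PP^n$ is independent of it. For cubics we will also need to pass from the cover back to its branch locus.

\begin{lemma}\label{lem:cancel}
Let $d=3$. If $Z_f$ and $Z_g$ are projectively equivalent, then $f\sim g$.
\end{lemma}

\begin{proof}
The hypothesis gives one cubic form $F$ on $\C^{n+2}$ and two linear coordinate systems in which $F=w^3-f(x)=w'^3-g(x')$. Let $v=\partial/\partial w$ and $v'=\partial/\partial w'$ be the corresponding coordinate vectors, so that $\partial_vF=3w^2$ and $\partial_{v'}F=3w'^2$.

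If $w$ and $w'$ are proportional, then $H_f$ and $H_g$ are the same hyperplane section of $\{F=0\}$. Otherwise the identity
\[
6\,w(v')\,w=\partial_v\partial_{v'}F=6\,w'(v)\,w'
\]
forces $w(v')=w'(v)=0$. Complete $w,w'$ to a coordinate system by linear forms $y$ vanishing on $v$ and $v'$. Then $F=w^3+w'^3+h(y)$ for some cubic $h$, and exchanging $w$ with $w'$ exchanges the two hyperplane sections.
\end{proof}

\section{Compactly supported forms and K\"ahler metrics}\label{sec:metrics}

Let $V$ be a smooth affine variety of dimension $n$. An \emph{ample completion} of $V$ is a smooth projective variety $\overline V\supset V$ with an effective ample divisor $D$ whose support is $\overline V\setminus V$. One exists by resolving a projective closure of $V$ with centers at infinity. Give $\mathcal O(D)$ a Hermitian metric of positive curvature, let $s$ be its canonical section, and put
\[
\psi=-\log\|s\|^2,\qquad \omega=\dd\dc\psi .
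\]
Then $\psi$ is a strictly plurisubharmonic exhaustion of $V$, and $\omega$ extends to a K\"ahler form on $\overline V$. Extension by zero defines $j_*:H^n_c(V)\to H^n(\overline V)$.

\subsection{Approximation by compactly supported forms}

The first step is the standard fact that a divisor has zero capacity.

\begin{lemma}\label{lem:cutoff}
For $T>0$ there are functions $\chi_T\in C^\infty_c(V)$, with values in $[0,1]$ and equal to $1$ on $\{\psi\leq T\}$, such that $\|\dd\chi_T\|_\omega\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Fix a smooth $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_T=\theta(\psi/T)$ and $\kappa(t)=\int_t^\infty\theta'(u)^2\,\dd u$. The form $\kappa(\psi/T)\,\dc\psi\wedge\omega^{n-1}$ has compact support in $V$, and its differential is
\[
-\frac1T\,\theta'(\psi/T)^2\,\dd\psi\wedge\dc\psi\wedge\omega^{n-1}+\kappa(\psi/T)\,\omega^n.
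\]
Stokes' theorem therefore gives
\[
\int_V\dd\chi_T\wedge\dc\chi_T\wedge\omega^{n-1}
=\frac1T\int_V\kappa(\psi/T)\,\omega^n
\leq\frac{\kappa(0)}T\int_{\overline V}\omega^n.
\]
The left side is $(n-1)!\,\|\dd\chi_T\|_\omega^2$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $a\in H^n_c(V;\C)$, and let $\alpha$ be a smooth closed form on $\overline V$ representing $j_*a$. There are closed forms $\eta_T$ with compact support in $V$, all representing $a$ in $H^n_c(V;\C)$, such that $\|\eta_T-\alpha\|_\omega\to0$.
\end{lemma}

\begin{proof}
Choose a compactly supported representative $\eta$ of $a$, and write $\alpha=\eta+\dd\beta$ with $\beta$ smooth on $\overline V$. The form $\eta_T=\eta+\dd(\chi_T\beta)$ represents $a$, and
\[
\eta_T-\alpha=\dd\chi_T\wedge\beta+(\chi_T-1)\,\dd\beta .
\]
Both $\beta$ and $\dd\beta$ are bounded. The first term tends to zero by Lemma~\ref{lem:cutoff}, and the second by dominated convergence.
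\end{proof}

\subsection{Prescribing the metric on a compact set}

The next construction is familiar from the study of rational convexity; compare Duval--Sibony~\cite{DS}. It is here that we need a potential defined on all of $V$.

\begin{lemma}\label{lem:transplant}
Let $\varphi$ be any smooth strictly plurisubharmonic function on $V$, and let $K\subset V$ be compact. There are $\varepsilon>0$ and a K\"ahler form $\widetilde\omega$ on $\overline V$, cohomologous to $\omega$, such that $\widetilde\omega=\varepsilon\,\dd\dc\varphi$ on a neighborhood of $K$.
\end{lemma}

\begin{proof}
Take $c$ with $K\subset\{\psi<c\}$. Let $\lambda:\R\to\R$ be smooth, convex and nondecreasing, constant on $(-\infty,c]$, and equal to the identity on $[c+1,\infty)$. Then $\dd\dc(\lambda\circ\psi)\geq0$. Let $\rho\in C_c^\infty(V)$ equal $1$ near $\{\psi\leq c+1\}$. The function
\[
u=\lambda\circ\psi-\psi+\varepsilon\rho\varphi
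\]
has compact support in $V$, so $\widetilde\omega=\omega+\dd\dc u$ is a smooth closed form on $\overline V$ in the class of $\omega$.

On $\{\psi\leq c+1\}$ we have $\widetilde\omega=\dd\dc(\lambda\circ\psi)+\varepsilon\,\dd\dc\varphi>0$, and the first summand vanishes on $\{\psi<c\}$. On the rest of $\overline V$ we have $\widetilde\omega=\omega+\varepsilon\,\dd\dc(\rho\varphi)$. This is positive for small $\varepsilon$, since $\rho\varphi$ is a fixed smooth function with compact support.
\end{proof}

We have no control over $\varepsilon$ as $K$ grows, and none will be needed. Replacing a metric by $\varepsilon$ times itself multiplies the squared pointwise norm of an $n$-form by $\varepsilon^{-n}$ and the volume form by $\varepsilon^n$. Hence, for every $n$-form $\eta$ supported in $K$,
\begin{equation}\label{eq:scale}
\|\eta\|_{\widetilde\omega}=\|\eta\|_{\dd\dc\varphi}.
\end{equation}

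\section{The middle Hodge structure as an analytic invariant}\label{sec:hodge}

We now describe the Hodge structure on $\Lambda(V)$, prove its invariance, and compute it for the cyclic covers.

\subsection{The Hodge structure and its norm}

Keep the notation of Section~\ref{sec:metrics}. If $b\in H^{r,s}(\overline V)$ is primitive for $[\omega]$ and $r+s=n$, its harmonic representative $\gamma$ for any K\"ahler form $\widetilde\omega\in[\omega]$ is a primitive $(r,s)$-form. The Hodge--Riemann relations give
\begin{equation}\label{eq:HR}
\|\gamma\|^2_{\widetilde\omega}=\Big|\int_{\overline V}b\cup\overline b\,\Big|.
\end{equation}
In particular this norm is independent of $\widetilde\omega$.

\begin{lemma}\label{lem:lambda}
The map $j_*$ identifies $\Lambda(V)$, with its pairing, with a Hodge substructure of the primitive part of $H^n(\overline V;\Z)/\mathrm{torsion}$.
\end{lemma}

\begin{proof}
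The map $j_*$ is a morphism of mixed Hodge structures~\cite{Deligne}, so its image is a Hodge substructure. Since $\omega$ is exact on $V$, we have $[\omega]\cup j_*a=j_*([\omega|_V]\cup a)=0$, and the image is primitive. By the Hodge--Riemann relations the cup product is nondegenerate on it. As $j_*$ preserves cup products, the classes with torsion image are exactly those in the radical.
\end{proof}

This defines the polarized Hodge structure on $\Lambda(V)$. The proof below allows arbitrary ample completions on the two sides, so it also shows that this structure is independent of the choice.

\subsection{Proof of Theorem~\ref{thm:hodge}}

Use the biholomorphism to regard $V$ and $V'$ as one complex manifold. It then has two ample completions $\overline V$ and $\overline{V'}$, with data $(\psi,\omega,j_*)$ and $(\psi',\omega',j'_*)$. The lattices $\Lambda(V)$ and $\Lambda(V')$ coincide, as do their pairings. We must show that if $a\in H^n_c(V;\C)$ and $j_*a$ has type $(p,q)$, then $b=j'_*a$ has type $(p,q)$.

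Represent $j_*a$ by a closed $(p,q)$-form $\alpha$ on $\overline V$, and take the forms $\eta_T$ of Lemma~\ref{lem:approx}. Each $\eta_T$, extended by zero, is a smooth closed form on $\overline{V'}$ representing the same class $b$. Fix $(r,s)\neq(p,q)$ with $r+s=n$. The component $b^{r,s}$ is primitive for $[\omega']$ by Lemma~\ref{lem:lambda}.

Apply Lemma~\ref{lem:transplant} to $\overline{V'}$, with $\varphi=\psi$ and $K=\supp\eta_T$. We obtain a K\"ahler form $\widetilde\omega_T\in[\omega']$ which is a constant multiple of $\omega$ near $K$. Harmonic projection for $\widetilde\omega_T$ is an orthogonal projection, and it commutes with the decomposition into types. It therefore sends the component $\eta_T^{r,s}$ to the harmonic representative of $b^{r,s}$. Using \eqref{eq:HR}, then \eqref{eq:scale}, and then $\alpha^{r,s}=0$, we find
\[
\Big|\int_{\overline{V'}}b^{r,s}\cup\overline{b^{r,s}}\,\Big|
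\ \leq\ \|\eta_T^{r,s}\|^2_{\widetilde\omega_T}
\ =\ \|\eta_T^{r,s}\|^2_{\omega}
\ \leq\ \|\eta_T-\alpha\|_\omega^2 .
\]
The left side does not depend on $T$, and the right side tends to zero. By \eqref{eq:HR}, $b^{r,s}=0$. Thus each summand of one Hodge decomposition lies in the corresponding summand of the other, and the two decompositions agree.\hfill$\square$

\subsection{Application to the cyclic covers}

For $f\in B$, let $P_f$ be the primitive part of the free abelian group $H^n(Z_f;\Z)$. It is a polarized Hodge structure with an action of $\mu_d$.

\begin{proposition}\label{prop:isometry}
Let $n\geq2$. If $U_f$ and $U_g$ are biholomorphic, there is a Hodge isometry $P_f\to P_g$ which intertwines the actions of $\mu_d$ up to an automorphism of $\mu_d$.
\end{proposition}

\begin{proof}
The variety $Z_f$ is an ample completion of $V_f$, and the sequence
\[
H^n_c(V_f;\Z)\xrightarrow{\ j_*\ }H^n(Z_f;\Z)\longrightarrow H^n(H_f;\Z)
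\]
is exact. The Gysin map $H^n(H_f;\Z)\to H^{n+2}(Z_f;\Z)$ is Poincar\'e dual to $H_{n-2}(H_f;\Z)\to H_{n-2}(Z_f;\Z)$, which is an isomorphism by the Lefschetz hyperplane theorem. Its composite with restriction is cup product with the hyperplane class. The image of $j_*$ is therefore $P_f$, and $\Lambda(V_f)=P_f$ equivariantly. Now apply Theorem~\ref{thm:hodge} to the biholomorphism of Lemma~\ref{lem:lift}.
\end{proof}

\section{Recovering the equation}\label{sec:torelli}

The generic Torelli theorem for hypersurfaces \cite{Donagi,Voisin22,LinZhang} does not apply directly to $Z_f$, which is a special hypersurface of $\PP^{n+1}$. We adapt Donagi's method~\cite{Donagi} to one eigenspace of $\mu_d$. Throughout this section we assume
\begin{equation}\label{eq:range}
n\geq3,\qquad d\geq3,\qquad (n,d)\neq(3,3),(4,3).
\end{equation}
These conditions imply $\sigma:=(n+1)(d-2)\geq2d$.

\subsection{The Jacobian ring and the eigenspaces}

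Let $J^f\subset S$ be the ideal of the partial derivatives of $f\in B$, and put $R^f=S/J^f$. We omit the superscript when $f$ is fixed. The partial derivatives form a regular sequence, so $\dim R_k$ is independent of $f$. By Macaulay's theorem $R_\sigma\cong\C$, and the pairings $R_k\times R_{\sigma-k}\to R_\sigma$ are perfect. Since $R$ is generated in degree one, it follows that
\begin{equation}\label{eq:faithful}
u\in R_m,\quad uR_k=0,\quad k\geq0,\quad k+m\leq\sigma\qquad\Longrightarrow\qquad u=0.
\end{equation}

The tangent space at $f$ of the orbit $Gf$ is $J^f_d$. All orbits in $B$ thus have the same dimension, and so all are closed in $B$. Since $B$ is affine and $G$ is reductive, the fibers of the quotient morphism $\pi:B\to B/\!/G$ are exactly the orbits. The differential of $\pi$ at $f$ vanishes on $J_d^f$.

The Jacobian ring of $w^d-f$ is $R[w]/(w^{d-1})$. We use Griffiths' residue description of primitive cohomology \cite{Griffiths}, \cite[Vol.~II, Chapter~6]{VoisinBook} in the following form. The space $P_f\otimes\C$ is the sum of the eigenspaces $P_{f,j}$, $1\leq j\leq d-1$, on which $\zeta\in\mu_d$ acts by $\zeta^j$. If $\Omega$ is the standard volume form of degree $n+2$ on $\PP^{n+1}$, there are isomorphisms
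\begin{equation}\label{eq:griffiths}
R_{(q+1)d-n-1-j}\ \xrightarrow{\ \sim\ }\ \Gr_F^{\,n-q}P_{f,j},\qquad
A\longmapsto q!\,\Res\frac{A\,w^{j-1}\,\Omega}{(w^d-f)^{q+1}}.
\end{equation}
The Gauss--Manin derivative in a direction $\dot f\in S_d$ induces a map $\Gr_F^{n-q}\to\Gr_F^{n-q-1}$, which under \eqref{eq:griffiths} is multiplication by $\dot f$. Each $R_k$ with $0\leq k\leq\sigma$ and $d\nmid k+n+1$ occurs for exactly one pair $(q,j)$.

\begin{lemma}\label{lem:equivariant}
The Hodge isometry of Proposition~\ref{prop:isometry} commutes with $\mu_d$.
\end{lemma}

\begin{proof}
It permutes the eigenspaces and preserves their Hodge numbers. By \eqref{eq:griffiths}, the nonzero piece of $P_{f,j}$ with the least $q$ is $R_k$, where $0\leq k\leq d-1$ and $k\equiv-(n+1+j)\pmod d$. We have $\dim R_k=\binom{n+k}{n}$ for $k\leq d-2$, and
\[
\dim R_{d-1}-\dim R_{d-2}=\binom{n+d-2}{n-1}-(n+1)\geq\binom{n+1}2-(n+1)>0 .
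\]
The dimension of this piece therefore determines $k$, and hence $j$. So the permutation is trivial.
\end{proof}

\subsection{Reconstruction from one multiplication map}

For integers $a\leq b$, define
\[
T^f_{a,b}=\{\phi\in\Hom(R_a,R_b):\ x\,\phi(y)=y\,\phi(x)\text{ for all }x,y\in R_a\}.
\]
The following is a case of the symmetrizer lemma of Donagi and Green~\cite{Donagi,DG}. We include a proof in order to fix the numerical range.

\begin{lemma}\label{lem:symmetrizer}
If $1\leq a\leq d-1$ and $a\leq b\leq d$, multiplication defines an isomorphism $R_{b-a}\to T^f_{a,b}$.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{eq:faithful}. Let $\phi\in T^f_{a,b}$, put $m=\sigma-b$, and note that $m\geq d>a$. Fix an isomorphism $\ell:R_\sigma\to\C$, and define a linear form on $S_a\otimes S_m$ by $L(x\otimes z)=\ell(\phi(x)z)$. The condition on $\phi$ gives
\begin{equation}\label{eq:swap}
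L(x\otimes yz)=L(y\otimes xz),\qquad x,y\in S_a,\quad z\in S_{m-a}.
\end{equation}

Write a monomial $N$ of degree $a+m$ as a product of $a+m$ variables. Each $a$-element subset of these factors gives a divisor $x$ of $N$ and a number $L(x\otimes N/x)$. Disjoint subsets give the same number by \eqref{eq:swap}. If two subsets differ in one element, there is a third disjoint from both, because $a+m\geq2a+1$. Hence all subsets give the same number, and $L$ factors through a linear form on $S_{a+m}$.

That form vanishes on $S_aJ_m$, which equals $J_{a+m}$ since $m\geq d-1$. By Macaulay's theorem it is $\ell(u\,\cdot\,)$ for some $u\in R_{b-a}$. Thus $\ell\big((\phi(x)-ux)z\big)=0$ for all $z\in R_{\sigma-b}$, and $\phi(x)=ux$.
\end{proof}

Call a triple $(A,A',A'')$ of linear isomorphisms $R^f_i\to R^g_i$, in the degrees $i=a,b,a+b$ respectively, \emph{multiplicative} if $A''(xy)=A(x)A'(y)$ for all $x\in R^f_a$ and $y\in R^f_b$.

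\begin{proposition}\label{prop:reconstruct}
Let $k\in\{1,d-1\}$. If there is a multiplicative triple in degrees $(k,d,k+d)$, then $f\sim g$.
\end{proposition}

\begin{proof}
Let $(A,A',A'')$ be multiplicative in degrees $(a,b,a+b)$, with $a,b$ as in Lemma~\ref{lem:symmetrizer}. Then $\phi\mapsto A'\phi A^{-1}$ is an isomorphism $T^f_{a,b}\to T^g_{a,b}$. By the lemma it corresponds to an isomorphism $C:R^f_{b-a}\to R^g_{b-a}$ for which $(A,C,A')$ is multiplicative in degrees $(a,b-a,b)$.

One application of this step to the given triple produces, after reordering if necessary, a multiplicative triple $(A,C_{d-1},C_d)$ in degrees $(1,d-1,d)$. Repeating it with $a=1$ and $b=d-1,\dots,1$ produces isomorphisms $C_{d-2},\dots,C_0$ with $C_b(xu)=A(x)C_{b-1}(u)$. Therefore
\[
C_d(y_1\cdots y_d)=C_0(1)\,A(y_1)\cdots A(y_d),\qquad y_1,\dots,y_d\in R_1^f=S_1 .
\]
It follows that the linear change of variables $A$ carries $J^f_d$ onto $J^g_d$. We may thus assume $J^f_d=J^g_d$.

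We finish by the argument of Mather--Yau~\cite{MY}. The forms $f_t=(1-t)f+tg$ lie in $B$ for $t$ in a cofinite, hence connected, subset of $\C$ containing $0$ and $1$. For these $t$ the space $J^{f_t}_d$ is contained in $J_d^f$ and has the same dimension, so the two are equal. By Euler's identity the velocity $g-f$ lies in this space. Hence $\pi(f_t)$ is constant, and $f\sim g$.
\end{proof}

\subsection{The locus of Hodge isometries}

Let $\I$ be the set of triples $(f,g,\Theta)$, where $f,g\in B$ and $\Theta:P_f\to P_g$ is a $\mu_d$-equivariant Hodge isometry.

Cattani--Deligne--Kaplan~\cite[Theorem~1.1]{CDK} prove the following. For a polarized integral variation of Hodge structure of weight zero on a smooth algebraic variety, with polarization $Q$, and for any constant $c$, the integral classes $u$ of type $(0,0)$ with $Q(u,u)\leq c$ form an algebraic variety which is finite over the base. Apply this to $\Hom(P_f,P_g)$ over $B\times B$. The polarization is a fixed multiple of $\operatorname{tr}(\Theta^*\Theta')$, where $\Theta^*$ is the adjoint, so all isometries have the same norm. Being an equivariant isometry is preserved by parallel transport. Hence $\I$ is a union of connected components of such a variety. We give it the reduced structure, and denote its projections to $B$ by $\pr_1$ and $\pr_2$.

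Put $k=1$ if $d\nmid n+2$, and $k=d-1$ if $d\mid n+2$. In either case $d\nmid k+n+1$, because $d\geq3$, and also $k+d\leq\sigma$. So $R_k$ and $R_{k+d}$ are consecutive Hodge pieces of one eigenspace. A point $(f,g,\Theta)\in\I$ therefore gives isomorphisms $\Theta_i:R^f_i\to R^g_i$ for $i=k$ and $i=k+d$.

\begin{lemma}\label{lem:tangent}
Suppose a holomorphic arc in $\I$ passes through $(f,g,\Theta)$, and its projection to $B\times B$ has velocity $(\dot f,\dot g)$ there. Then
\begin{equation}\label{eq:tangent}
\Theta_{k+d}(\dot f\,x)=\dot g\,\Theta_k(x)\qquad\text{for all }x\in R^f_k.
\end{equation}
Moreover $\dot f\in J^f_d$ if and only if $\dot g\in J^g_d$.
\end{lemma}

\begin{proof}
Along the arc, $\Theta$ is flat and preserves the Hodge filtrations and the eigenspaces. It therefore intertwines the maps induced by the Gauss--Manin connection on the graded pieces, which is \eqref{eq:tangent}. The last assertion follows from \eqref{eq:tangent} and \eqref{eq:faithful}.
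\end{proof}

\begin{proposition}\label{prop:generic}
Assume \eqref{eq:range}.
\begin{enumerate}
\item There is a nonempty Zariski open set $B^\circ\subset B$ such that $f\sim g$ whenever $(f,g,\Theta)\in\I$ and $f\in B^\circ$.
\item For each $f\in B$, the set $\pr_2(\pr_1^{-1}(f))$ is contained in finitely many orbits, whose number is bounded independently of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal C$ be an irreducible component of $\I$ on which $\pr_1$ is dominant. On a dense open subset, $\mathcal C$ is smooth and $\pr_1$ is a submersion. Let $(f,g,\Theta)$ be a point of this subset. By Lemma~\ref{lem:tangent}, the two linear maps from the tangent space of $\mathcal C$ to $R^f_d$ and to $R^g_d$ have the same kernel. The first is surjective, so they define an injection $\tau:R_d^f\to R_d^g$. It is bijective because the dimensions agree. Equation~\eqref{eq:tangent} says that $(\Theta_k,\tau,\Theta_{k+d})$ is multiplicative, and Proposition~\ref{prop:reconstruct} gives $f\sim g$.

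Thus $\pi\circ\pr_1=\pi\circ\pr_2$ on a dense subset of $\mathcal C$, and so on all of $\mathcal C$. The remaining components of $\I$ are finite in number. We obtain (1) by removing from $B$ the closures of their images under $\pr_1$.

For (2), an arc in the fiber $\pr_1^{-1}(f)$ has $\dot f=0$, and so $\dot g\in J_d^g$ by Lemma~\ref{lem:tangent}. Hence $\pi\circ\pr_2$ has zero differential on the smooth locus of each irreducible component of the fiber, and is constant on that component. Finally, the fibers of a morphism of finite type between algebraic varieties have a bounded number of irreducible components.
\end{proof}

\section{Proof of the main theorem}\label{sec:finish}

If $n=1$, then $H$ and $Y$ are points and $X$ is a curve whose punctured surface is simply connected, so the assertion is clear. Let $n\geq2$. By Proposition~\ref{prop:reduce}, it remains to compare forms $f,g\in B$ for which there is a biholomorphism $\Phi:U_f\to U_g$.

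\subsection{Degrees at most two or at least \texorpdfstring{$n+2$}{n+2}}

For $d\leq2$ the set $B$ is a single orbit. For $d\geq n+2$ we recall the classical argument; see \cite{Sakai}. Put $m=d+1$, and let $A(U_f)$ be the space of holomorphic $m$-canonical forms $s$ on $U_f$ with $\int|s|^{2/m}<\infty$. It depends only on the complex manifold $U_f$.

In coordinates $(z,t)$ with $H_f=\{t=0\}$, write $s=h\,(\dd z\wedge\dd t)^{\otimes m}$. If $|h|^{2/m}$ is integrable, the sub-mean value inequality gives $|h|^{2/m}\leq C|t|^{-2}$ locally, so $h$ is meromorphic. A pole of order $e$ is integrable exactly when $e\leq m-1$. Hence
\[
A(U_f)=H^0\big(\PP^n,\,mK_{\PP^n}+(m-1)H_f\big).
\]
This line bundle has degree $m(d-n-1)-d\geq1$. The map from $U_f$ to projective space defined by $A(U_f)$ is thus the restriction of a Veronese embedding $\nu_f$ of $\PP^n$, and likewise for $g$. Pullback by $\Phi$ induces a projective linear isomorphism $\Psi$ with $\Psi\circ\nu_f=\nu_g\circ\Phi$ on $U_f$. Taking closures of the images, we see that $\nu_g^{-1}\circ\Psi\circ\nu_f$ is an automorphism of $\PP^n$ extending $\Phi$. So $f\sim g$.

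\subsection{Cubic surfaces and cubic threefolds}

Let $d=3$ and $n\in\{3,4\}$. Proposition~\ref{prop:isometry} gives a Hodge isometry $\Theta:P_f\to P_g$.

If $n=3$, then $\Theta$ identifies the principally polarized intermediate Jacobians of the cubic threefolds $Z_f$ and $Z_g$. A smooth cubic threefold is determined by this invariant, by Clemens--Griffiths~\cite{CG}.

If $n=4$, then $Z_f$ and $Z_g$ are cubic fourfolds. Their primitive lattices have discriminant group $\Z/3\Z$. Hence one of $\pm\Theta$ extends to a Hodge isometry $H^4(Z_f;\Z)\to H^4(Z_g;\Z)$ preserving the square of the hyperplane class. By Voisin~\cite{Voisin86}, two smooth cubic fourfolds related by such an isometry are isomorphic.

In both cases $Z_f\cong Z_g$. The isomorphism is projective linear, since the Picard groups are generated by the hyperplane class. Lemma~\ref{lem:cancel} gives $f\sim g$.

\subsection{Quartic surfaces}

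Let $(n,d)=(3,4)$, and let $W_f\to\PP^3$ be the double cover branched along $H_f$. The complement of its ramification divisor is $V_f/\mu_2$. That divisor is ample and is isomorphic to the K3 surface $H_f$, which has $H^3(H_f;\Z)=0$. Therefore
\[
\Lambda(V_f/\mu_2)=H^3(W_f;\Z)/\mathrm{torsion}.
\]
The biholomorphism of Lemma~\ref{lem:lift} descends to $V_f/\mu_2\to V_g/\mu_2$, since $\mu_2$ is the only subgroup of order two in $\mu_4$. By Theorem~\ref{thm:hodge}, the principally polarized intermediate Jacobians of $W_f$ and $W_g$ are isomorphic.

A smooth quartic double solid is determined by its principally polarized intermediate Jacobian; see Voisin~\cite{Voisin88} and Debarre~\cite{Debarre}. So $W_f\cong W_g$. The double covering is the morphism defined by the ample generator of the Picard group, so the branch surfaces are projectively equivalent and $f\sim g$.

Together with the previous two subsections, this proves part (2) of the theorem. In the cases listed there, parts (1) and (3) follow at once.

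\subsection{The remaining degrees}

Every other pair $(n,d)\neq(2,3)$ satisfies \eqref{eq:range}. By Proposition~\ref{prop:isometry} and Lemma~\ref{lem:equivariant}, the biholomorphism $\Phi$ gives a point $(f,g,\Theta)\in\I$. Parts (1) and (3) are then the two assertions of Proposition~\ref{prop:generic}, and Theorem~\ref{thm:main} is proved.\hfill$\square$

\end{document}
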